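# Convolutions of non-linear self-conformal measures with arbitrary measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a totally non-linear self-conformal measure on $\mathbb R^d$, none of whose cylinders lies in a hyperplane. We prove that $\dim(\mu*\nu)=\min\{d,\dim\mu+\dim\nu\}$ for every exact-dimensional measure $\nu$, and that $\mu*\nu$ is absolutely continuous when $\dim\mu+\dim\nu>d$. On the line, and in the plane when $\mu$ is not carried by an analytic curve, both conclusions hold for every Borel probability measure $\nu$. There they follow from an $L^q$ smoothing estimate for convolution with $\mu$. No separation condition is assumed.

## 1. Introduction

Let $U\subset\mathbb R^d$ be bounded, open and convex. An injective map $U\to\mathbb R^d$ is *conformal* if it is real-analytic with non-vanishing derivative ($d=1$), holomorphic ($d=2$), or Möbius ($d\ge3$). Let $\Phi=\{f_a\}_{a\in\mathcal A}$ be a finite family of conformal maps with $\overline{f_a(U)}\subset U$ and $\sup\|Df_a\|<1$. It is *totally non-linear* if no conformal $g$ makes all the maps $gf_ag^{-1}$ affine. This is the setting of the main theorem of [Py].

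Let $K$ be the attractor and let $\mu=\sum p_af_a\mu$ be the self-conformal measure with weights $p_a>0$. The sets $f_w(K)$, where $f_w=f_{w_1}\circ\dots\circ f_{w_n}$, are the *cylinders*. For a measure $\nu$ write $\dim\nu=\inf\{\dim_HE:\nu(E)>0\}$, and put $\alpha=\dim\mu$. By Feng and Hu [FH], $\mu$ is exact-dimensional. We ask for which probability measures $\nu$ the following hold:

$$\dim(\mu*\nu)=\min\{d,\alpha+\dim\nu\},\tag{1.1}$$
$$\alpha+\dim\nu>d\ \Longrightarrow\ \mu*\nu\ \text{ is absolutely continuous.}\tag{1.2}$$

### Previous results

Dimension formulas of type (1.1) for two dynamically defined sets or measures on the line are due to Moreira [Mo], Hochman–Shmerkin [HS] and Bárány–Käenmäki–Pyörälä–Wu [BKPW], among others. The strongest results known to us in the non-linear setting are these.

* Pyörälä [Py] proved (1.1) when $\Phi$ is totally non-linear, $K$ lies in no analytic curve ($d=2$) or no hyperplane or sphere ($d\ge3$), and $\nu$ is *tangent-regular*. This is a proper subclass of the exact-dimensional measures that contains the Ahlfors-regular and self-conformal ones. He suggested that (1.1) may hold for all exact-dimensional $\nu$, and conjectured that only hyperplanes need to be excluded.
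* Algom, Rodriguez Hertz and Wang [ARW] proved (1.2) on the line, for $C^2$ systems not conjugate to linear ones, when $\nu$ is self-conformal or Ahlfors-regular. They also proved that all line projections of a totally non-linear planar self-conformal measure with $\alpha>1$ are absolutely continuous.

### New results

**Theorem A.** *Let $d\ge1$, let $\Phi$ be totally non-linear, and suppose that no cylinder lies in an affine hyperplane. Then (1.1) and (1.2) hold for every exact-dimensional $\nu$.*

When $\alpha>0$ the hypothesis on cylinders is necessary. Indeed, if a cylinder lies in a hyperplane $H$ and $\nu$ is Lebesgue measure on a ball of $H$, then $\dim(\mu*\nu)=d-1$. For $d\ne2$ the hypothesis just says that $K$ is not in a hyperplane, since for $d\ge3$ the smallest sphere or affine subspace containing $K$ is invariant. So Theorem A answers both of Pyörälä's questions, and adds absolute continuity.

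In dimensions one and two we remove every assumption on $\nu$. Here an analytic curve is a one-dimensional real-analytic submanifold, not necessarily connected, and $q'=q/(q-1)$.

**Theorem B.** *Let $\Phi$ be totally non-linear. Suppose that $d=1$ and $K$ is not a point, or that $d=2$ and $K$ lies in no analytic curve. For every $\varepsilon>0$ there are $q>1$ and $C$ such that*
$$\|\mu*\phi\|_q\le C\lambda^{-(\alpha-\varepsilon)/q'}\|\phi\|_q\tag{1.3}$$
*whenever $\lambda\ge1$ and $\phi$ is a Schwartz function with $\operatorname{spt}\hat\phi\subset\{\lambda/2\le|\xi|\le2\lambda\}$. Moreover, (1.1) and (1.2) hold for every Borel probability measure $\nu$.*

**Corollary C.** *In the setting of Theorem B, every non-empty Borel set $E$ satisfies*
$$\dim_H(K+E)=\min\{d,\dim_HK+\dim_HE\}.$$
*If $\dim_HK+\dim_HE>d$, then $K+E$ has positive Lebesgue measure.*

**Corollary D.** *In the setting of Theorem A, every orthogonal projection $\Pi$ onto a $k$-dimensional subspace satisfies $\dim\Pi\mu=\min\{k,\alpha\}$, and $\Pi\mu$ is absolutely continuous if $\alpha>k$.*

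Corollary D follows from Theorem A by taking $\nu$ to be Lebesgue measure on a ball in $\ker\Pi$. We do not know whether exact-dimensionality of $\nu$ can be dropped when $d\ge3$, or when $K$ lies on a planar curve.

### Method

To prove (1.3), we average translates of $\phi$ over longer and longer words, and group together the words whose maps have nearly the same second-order expansion. A decoupling inequality (§3) shows that groups can be merged at almost no cost. The non-linearity $f_w''/f_w'$ nearly determines the last letters of $w$, and this produces the gain (§4). To get the right gain we need the distribution of the non-linearity to have dimension at least $\alpha$. We prove this by running the same argument with the roles of position and non-linearity exchanged (§5).

The decoupling inequality combines Dolgopyat's cancellation argument [Do], in the spirit of Dyatlov–Jin [DJ], with a broad–narrow dichotomy as in Bourgain–Guth [BG]. It is an oscillatory relative of the recent projection theorems for uniformly perfect sets of directions [OS, CSWZ], which we do not use. Deriving smoothing from decoupling follows Pramanik–Seeger [PrS]. The dual system of non-linearities goes back to Sullivan [Su] and Moreira–Yoccoz [MY]; we use it in the form of [BKT].

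The remaining cases of Theorem A (§§6–7) combine equidistribution of derivatives with $L^1$ Littlewood–Paley estimates, as in [ARW]; see also [JS]. We prove the required spectral gap in all dimensions. For the line see [ARW2, BS].

## 2. Preliminaries

Let $\Omega=\mathcal A^{\mathbb N}$ carry the Bernoulli measure $\mathbb P$, and let $\pi:\Omega\to K$ be the coding map. Write $p_w$ for the probability of a word $w$ and $\bar w$ for its reversal. Fix $x_0\in K$ and put
$$r_w=\|Df_w(x_0)\|,\qquad x_w=f_w(x_0),\qquad k_w=(f_w-x_w)/r_w .$$

We shrink $U$ slightly, and for $d=1$ extend the maps holomorphically to a thin neighbourhood. This preserves total non-linearity: if $g$ linearises $\Phi$ on the smaller domain, then $g\circ f_a$ does so on the larger one, by analytic continuation. The following facts are standard.

* **(D1)** On $U$ we have $\|Df_w\|\asymp r_w$, $\|D^jf_w\|\lesssim_jr_w$ and $|f_wx-f_wy|\asymp r_w|x-y|$. Also $r_{wv}\asymp r_wr_v$, and $r_w\le\vartheta^{|w|}$ for some $\vartheta<1$.
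* **(D2)** The family $\{k_w\}$ is precompact in $C^2$, and its limits are conformal.
* **(D3)** There is $\chi>0$ such that, for each $\eta>0$, the probability $\mathbb P(|\log r_{\omega|n}+\chi n|>\eta n)$ decays exponentially. (Apply Hoeffding's inequality to long blocks.)
* **(D4)** If $K$ is not a point, then $\mu$ has no atoms. (An atom of maximal mass would belong to every cylinder.)

Let $\mathcal W(r)$ be the set of words $w$ with $r_w\le r$ that have no proper prefix with this property. These words partition $\Omega$ and satisfy $r_w\asymp r$.

The *spectrum* of a function is the support of its Fourier transform, taken with characters $e^{i\langle\xi,z\rangle}$. Let $P_\lambda$, $\lambda\in2^{\mathbb N}$, be smooth Littlewood–Paley projections. A finite measure $\sigma$ is absolutely continuous if $\sum_\lambda\|P_\lambda\sigma\|_q<\infty$ for some $q\geq 1$.

**Lemma 2.1.** *If (1.2) holds for all $\nu$, or for all exact-dimensional $\nu$, then (1.1) holds for the same class.*

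*Proof.* We have $(\nu*\sigma)(B(x+y,2r))\ge\nu(B(x,r))\sigma(B(y,r))$. So convolution with an exact-dimensional $\sigma$ raises upper and lower local dimensions by at most $\dim\sigma$. This gives the upper bound in (1.1).

For the lower bound put $s=\dim\nu$. We may assume that $\alpha>0$ and $\alpha+s\le d$. Take $t\in(d-\alpha-s,d-s)$ and a compactly supported Ahlfors $t$-regular measure $\sigma$. The average of $|\hat\sigma(g^T\xi)|^2$ over $g\in[1,2]\cdot O(d)$ is $O(|\xi|^{-t})$. For $0<s'<s$, write $\nu$ as a countable sum of measures $\nu_j$ of finite $s'$-energy. By the Fourier formula for energies, $\nu_j*g\sigma$ has finite $(s'+t)$-energy for almost every $g$.

Hence for some $g$ the measure $\nu*g\sigma$ has dimension $s+t$ (this is trivial if $s=0$), and it is exact-dimensional if $\nu$ is. By (1.2),
$$d=\dim(\mu*\nu*g\sigma)\le\dim(\mu*\nu)+t.$$
Let $t\downarrow d-\alpha-s$. ∎

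Using closed balls, put $I_q(\sigma,r)=\int\sigma(B(x,r))^{q-1}d\sigma(x)$. Put $S_q(\sigma,r)=\sum_Q\sigma(Q)^q$, where $Q$ runs over the grid cubes of side $r$. For $1<q\le2$ we have $S_q(\sigma,r)\le I_q(\sigma,\sqrt d\,r)$ and, by Hölder's inequality, $I_q(\sigma,Ar)\le C_A^{q-1}S_q(\sigma,r)$. So passing between the two quantities, or changing $r$ by a bounded factor, costs only a factor $C^{q-1}$.

A family of probability measures has **property (M)** if for each $\varepsilon>0$ there are $q>1$ and $C$ such that $I_q(\sigma,r)\le Cr^{(\alpha-\varepsilon)(q-1)}$ for every $\sigma$ in the family and $0<r<1$. By Markov's inequality, for each $\varepsilon>0$ there is then $\gamma>0$ with
$$\sigma\{x:\sigma(B(x,r))>r^{\alpha-\varepsilon}\}\lesssim r^\gamma.\tag{2.1}$$

The next lemma is essentially known [PS, SS, ARW].

**Lemma 2.2.** *The measure $\mu$ has property (M). Moreover, $\dim\mu$ is lower semicontinuous in $(p_a)$, even if zero weights are allowed.*

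*Proof.* Let $Q$ be a cube of side $rs$. Hölder's inequality, applied to the words of $\mathcal W(r)$ whose cylinders meet $Q$, gives
$$\mu(Q)^q\le\sum_{w\in\mathcal W(r)}p_w\,(f_w\mu)(Q)^q\inf_{x\in f_wK}\mu(B(x,Cr))^{q-1}.$$
Summing over $Q$ gives $S_q(\mu,rs)\le C^{q-1}S_q(\mu,r)S_q(\mu,s)$, with $C$ independent of $q$ and of the weights.

As $q\downarrow1$, the quantity $-\log S_q(\mu,r)/(q-1)$ tends to the entropy of $\mu$ at scale $r$. By exact-dimensionality this entropy is $(\alpha+o(1))\log(1/r)$. So for any given $C'$ we can fix $r$ and then $q$ with $(C')^{q-1}I_q(\mu,r)<r^{(\alpha-\varepsilon)(q-1)}$. Submultiplicativity now gives (M). This strict inequality persists for nearby weights, because $I_q(\cdot,r)$ is upper semicontinuous. So the nearby measures have dimension at least $\alpha-\varepsilon$. ∎

**Lemma 2.3.** *Either $k(K)\subset\mathbb R^{d-1}$ for some conformal map $k$, or the following holds:*

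**(ND)** *No non-zero real-analytic function on $U$ vanishes on $K$.*

*Proof.* Suppose such a function vanishes on $K$. Then one of its derivatives $Q$, possibly of order zero, vanishes on $K$ and has $\nabla Q(x)\ne0$ at some point $x=\pi\omega$. For $w=\omega|n$ and $y\in K$, Taylor's formula gives $\langle\nabla Q(x),k_w(y)\rangle=O(r_w)$. Take a limit using (D2), and rotate. ∎

For $d\le2$ put $N[f]=f''/f'$ and $f^*\phi=f'\cdot(\phi\circ f)$. For $d\ge3$ put $N[f]=\nabla\log\|Df\|$ and $f^*\phi=Df^T(\phi\circ f)$. In both cases $N[g\circ f]=N[f]+f^*N[g]$. Hence the limits $N_\omega=\lim_nN[f_{\omega_n}\circ\dots\circ f_{\omega_1}]$ exist and satisfy
$$N_{w\omega}=N[f_{\bar w}]+f_{\bar w}^*N_\omega,\qquad\|N_\omega-N_{\omega'}\|_{C^2}\lesssim\vartheta^{|\omega\wedge\omega'|}.\tag{2.2}$$
Here $\omega\wedge\omega'$ is the longest common prefix. The functions $N_\omega$ are analytic.

**Lemma 2.4** (compare [BKT]). *$\Phi$ is totally non-linear if and only if the functions $N_\omega$ are not all equal. In particular, total non-linearity passes to the iterates $\Phi^n=\{f_w:|w|=n\}$.*

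*Proof.* If $g$ linearises $\Phi$, then $N[f_w]+f_w^*N[g]=N[g]$ for all $w$, so every $N_\omega$ equals $N[g]$. Conversely, suppose every $N_\omega$ equals $N$, and let $k$ be a limit of $k_w$ with $|w|\to\infty$. Then $N[k]=N=N[k\circ f_a]$, so each $kf_ak^{-1}$ is affine. ∎

## 3. A decoupling inequality

In §§3–5 we have $d\le2$, and we identify $\mathbb R^d$ with $\mathbb K=\mathbb R$ or $\mathbb C$. For a function $b$ on $\Omega$ put
$$b^w(\omega)=b(w\omega),\qquad[b]=\sup_{\omega\ne\omega'}\vartheta^{-|\omega\wedge\omega'|}|b(\omega)-b(\omega')|.$$
Then $\operatorname{osc}b\le[b]$ and $[b^w]\le\vartheta^{|w|}[b]$.

Let $V$ be a three-dimensional $\mathbb K$-vector space of functions $\Omega\to\mathbb K$ of finite seminorm that contains the constants. Call $V$ **tame**, with constant $C_0\ge2$, if
$$[b^w]\le C_0\operatorname{osc}(\operatorname{Re}b^{wa})\quad\text{for all }b\in V,\text{ words }w\text{ and letters }a.\tag{3.1}$$

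We measure distances in $V^w=\{b^w:b\in V\}$ by $[\cdot]$. Modulo constants this is a normed space of real dimension at most $4$. So a ball of radius $R$ contains at most $(1+2R/r)^4$ points that are $r$-separated.

Fix maximal $1$-separated sets $\mathcal C_w\subset V^w$. For $b\in V^w$, let $c\mapsto\psi_c(b)$ be the uniform probability distribution on $\{c\in\mathcal C_w:[b-c]\le2\}$. If $[b-b']\le1$, then some $c$ has $\psi_c(b),\psi_c(b')\ge5^{-4}$.

For $g:\Omega\to\mathbb C$ put $|g|_*=\max(\|g\|_\infty,[g]/8)$, so that $|gh|_*\le2|g|_*|h|_*$. Given $1<q\le2$ and $0<\kappa<1$, a **packet** is a function $F(z,\omega)$ on $\mathbb K\times\Omega$ whose spectrum in $z$ lies in $B(1,\kappa)$ and for which
$$\|F\|=\Big(\int|F(z,\cdot)|_*^q\,dz\Big)^{1/q}<\infty .$$
Write $F^u(z,\omega)=F(z,u\omega)$ and $T_bF(z,\omega)=F(z-b(\omega),\omega)$. Note that $\|F^u\|\le\|F\|$.

**Lemma 3.1.** *If $\|b\|_\infty+[b]\le R$, then $\|T_bF-e^{-i\operatorname{Re}b}F\|\le C_R\kappa\|F\|$. If only $[b]\le R$ is assumed, then $\|T_bF\|\le C_R\|F\|$.*

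*Proof.* Take a Schwartz function $\varphi$ with $\hat\varphi=1$ on the unit ball. Convolution with $e^{i\operatorname{Re}y}\kappa^d\varphi(\kappa y)$ fixes $F$. Therefore
$$(T_bF-e^{-i\operatorname{Re}b}F)(z,\cdot)=\int F(z-y,\cdot)\,e^{i\operatorname{Re}(y-b)}\kappa^d\big(\varphi(\kappa y-\kappa b)-\varphi(\kappa y)\big)\,dy .$$
The $|\cdot|_*$-norm of the kernel is $O_R(\kappa^{d+1}(1+\kappa|y|)^{-d-1})$, so Minkowski's inequality gives the first claim. The second follows because translation by a constant is an isometry. ∎

**Lemma 3.2.** *Let $V$ be tame. There is $A=A(C_0,\vartheta)$ such that the following holds if $L$ is large, then $q$ is close enough to $1$, and then $\kappa$ is small enough. Given a word $v$ and finitely many packets $F_b$, $b\in\mathcal C_v$, put*
$$F_{u,c}=\sum_b\psi_c(b^u)\,T_{b^u-c}F_b^u\qquad(u\in\mathcal A^L,\ c\in\mathcal C_{vu}).$$
*Then*
$$\sum_up_u\sum_c\|F_{u,c}\|^q\le A^{q-1}\sum_b\|F_b\|^q.$$
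*The thresholds for $L,q,\kappa$ depend on $V$ only through $C_0$.*

The essential point is that $A$ does not depend on $L$.

*Proof.* Put $R=4C_0^L$ and $M=(1+4R)^4$.

**Step 1: a scalar inequality.** Take at most $M$ points $b\in\mathcal C_v$ and functions $g_b$ on $\Omega$. Put
$$g_{u,c}=\sum_b\psi_c(b^u)\,e^{-i\operatorname{Re}(b^u-c)}g_b^u,\qquad x_b=|g_b|_*,\qquad y_{u,c}=\sum_b\psi_c(b^u)x_b .$$
We claim that, for some $A_1=A_1(C_0,\vartheta)$,
$$\sum_{u,c}p_u|g_{u,c}|_*^q\le A_1^{q-1}\sum_bx_b^q.\tag{3.2}$$
Normalise so that $\sum x_b=1$, and assume $\vartheta^L\le1/4$. Then
$$\|g_{u,c}\|_\infty\le y_{u,c},\qquad[g_{u,c}]/8\le y_{u,c}/2,\qquad\sum_cy_{u,c}=1.\tag{3.3}$$

Call $b$ *heavy* if $x_b\ge M^{-3}$. Let $R_0=R_0(C_0,\vartheta)$ be large. Say that $b$ and $b'$ *conflict* if $[b-b']\ge R_0$ but $[(b-b')^u]\le1/R_0$ for some $u\in\mathcal A^L$.

*Case 1: two heavy points $b,b'$ conflict.* Put $h=b-b'$, and let $w$ be the shortest prefix of $u$ with $[h^w]\le1$. By (3.1), appending a letter divides the seminorm by at most $C_0$. Hence $[h^w]\ge1/C_0$, and both $|w|$ and $L-|w|$ are at least $j=\log R_0/\log C_0-1$. By (3.1) again,
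$$C_0^{-2}\le\operatorname{osc}(\operatorname{Re}h^w)\le1 .$$

By compactness there is $\gamma_0=\gamma_0(C_0)\in(0,1)$ such that
$$\min\big(|e^{-it}z_1+z_2|,\,|e^{-it'}z_1+z_2|\big)\le2-2\gamma_0$$
whenever $|z_1|,|z_2|\le1$ and $C_0^{-2}\le|t-t'|\le1$.

Consider $G=e^{-i\operatorname{Re}h}g_b/x_b+g_{b'}/x_{b'}$. On the sequences beginning with $w$, the functions $g_b/x_b$ and $g_{b'}/x_{b'}$ oscillate by at most $8\vartheta^j$. So $|G(\omega)|\le2-2\gamma_0+16\vartheta^j$ for one such sequence $\omega$. Let $u'=\omega|L$. Since $[G^w]\le17$, we obtain
$$\|G^{u'}\|_\infty\le2-2\gamma_0+33\vartheta^j\le2-\gamma_0,$$
provided $R_0$ is large enough.

As $[h^{u'}]\le1$, some $c$ has $\psi_c(b^{u'}),\psi_c(b'^{u'})\ge5^{-4}$. For this $c$, the last estimate and (3.3) give
$$|g_{u',c}|_*\le y_{u',c}-\gamma_05^{-4}M^{-3}.$$
Thus $\sum_{u,c}p_u|g_{u,c}|_*\le1-\gamma_1$, where $\gamma_1=\gamma_05^{-4}M^{-3}(\min_a p_a)^L$. Every $|g_{u,c}|_*$ is at most $1$. So for $q$ close enough to $1$,
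$$\sum_{u,c}p_u|g_{u,c}|_*^q\le1-\gamma_1\le M^{1-q}\le\sum_bx_b^q .$$

*Case 2: no two heavy points conflict.* The ball of radius $2$ about $c$ is covered by $(1+8R_0)^4$ sets of diameter at most $1/R_0$. The heavy $b$ for which $b^u$ lies in one of these sets are within $R_0$ of each other. So at most $A_0=(1+8R_0)^8$ heavy points contribute to each $y_{u,c}$.

Put $m_b=1$ for heavy $b$ and $m_b=1/M$ otherwise. Then $\sum_b\psi_c(b^u)m_b\le A_0+1$, and Hölder's inequality gives
$$\sum_cy_{u,c}^q\le(A_0+1)^{q-1}\sum_bm_b^{1-q}x_b^q .$$
Since $\max x_b\ge1/M$, the points that are not heavy contribute a fraction $t\le1/M$ of $\sum x_b^q$. By concavity,
$$1-t+tM^{q-1}\le(1-t+tM)^{q-1}\le2^{q-1}.$$
This proves (3.2) with $A_1=2A_0+2$.

**Step 2: packets.** Partition $\mathcal C_v$ into the Voronoi cells of a maximal $R$-separated set. Each cell has diameter at most $2R$ and contains at most $M$ points. If $b$ and $b'$ both contribute to $F_{u,c}$, then $[b-b']\le4C_0^L=R$. So at most $5^4$ cells contribute to each $F_{u,c}$. At the cost of a factor $5^{4(q-1)}$, it therefore suffices to treat a single cell.

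No norm changes if we add a constant to $b$ and translate $F_b$ in the opposite direction, or if we add a constant to $c$. So we may assume that all the $b$ in the cell vanish at a common point, and that $\|b^u-c\|_\infty\le2R+2$ in every contributing term.

Use Lemma 3.1 to replace $T_{b^u-c}$ by multiplication by $e^{-i\operatorname{Re}(b^u-c)}$. Apply (3.2) with $g_b=F_b(z,\cdot)$, and integrate in $z$. This yields
$$\Big(\sum_{u,c}p_u\|F_{u,c}\|^q\Big)^{1/q}\le\big(A_1^{1/q'}+C_L\kappa\big)\Big(\sum_b\|F_b\|^q\Big)^{1/q}.$$
For small $\kappa$ the constant is at most $(2A_1)^{1/q'}$. ∎

## 4. A criterion for smoothing

Let $\rho_w$ denote either $r_w$ for all $w$, or $r_{\bar w}$ for all $w$.

**Proposition 4.1.** *Let $X:\Omega\to\mathbb K$ and let $V$ be tame. Suppose there are functions $s_v,t_v\in V^v$, scalars $\beta_{w,v},\Delta_{w,v}$, and continuous maps $Y_v:\Omega\to\mathbb K$ such that, uniformly in all words and sequences:*

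* **(H1)** $[\beta_1s_v+\beta_2t_v]\asymp|\beta_1|+|\beta_2|$ *for* $\beta_1,\beta_2\in\mathbb K$.
* **(H2)** $|\beta_{w,v}|\asymp\rho_w\rho_v$, $\ |\Delta_{w,v}|\lesssim1$, *and* $\ [X^{wv}-\beta_{w,v}(s_v+\Delta_{w,v}t_v)]\lesssim\rho_w\rho_v^3$.
* **(H3)** *The laws of the $Y_v$ have property (M), and*
$$|Y_v(\bar u\omega)-Y_v(\bar u'\omega')|\lesssim\rho_v^{-1}|\Delta_{wu,v}-\Delta_{w'u',v}|+\rho_u+\rho_{u'} .$$

*Then (1.3) holds with the law of $X$ in place of $\mu$. The numbers $q$ and $C$ depend on these data only through the constants in the hypotheses.*

*Proof.* **Setup.** Fix a small $\varepsilon>0$ and an integer $J\ge\max(6,1/\varepsilon)$. Choose $L$ large, with $A\le e^{\varepsilon\chi L}$, and then choose $q$ and $\kappa$ as in Lemma 3.2. Constants in $\lesssim$ may depend on these choices, but not on $\lambda$ or $\phi$. Constants in $O(\varepsilon)$ are absolute. We may assume that $\lambda$ is large.

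By a smooth partition of unity, we may assume that $\phi$ has spectrum in $B(\xi,\kappa|\xi|)$ with $|\xi|\asymp\lambda$. After the change of variable $z\mapsto\bar\xi z$, the spectrum lies in $B(1,\kappa)$ and $X$ is replaced by $Z=\bar\xi X$. Choose $\ell\in L\mathbb N$ such that $R=e^{\chi\ell}$ satisfies $|\xi|\asymp R^{3J-1}$. It suffices to prove
$$\|\mathbb E\,\phi(\cdot-Z)\|_q\lesssim R^{-3J(\alpha-O(\varepsilon))/q'}\|\phi\|_q.\tag{4.1}$$

Call a word whose length is a multiple of $\ell$ *typical* if each of its consecutive blocks $u$ of length $\ell$ satisfies $R^{-1-\eta}\le\rho_u\le R^{-1+\eta}$, where $\eta=\varepsilon/(10J)$. Put $r=R^{-3+\varepsilon}$. Call $u\in\mathcal A^{3\ell}$ *$v$-light* if, for some $\omega$, the law of $Y_v$ gives mass at most $r^{\alpha-\varepsilon}$ to $B(Y_v(\bar u\omega),r)$.

By (D3) and (2.1), for words of length at most $3J\ell$ each of these properties fails with probability $O(R^{-\gamma})$. The number $\gamma>0$ does not depend on our choice of $q$, so we may require $3J\alpha/q'\le\gamma$.

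Put $b_{w,v}=\bar\xi\beta_{w,v}(s_v+\Delta_{w,v}t_v)\in V^v$. Suppose that $wv$ is typical, with $|w|=3j\ell$, $|v|=(J-j)\ell$ and $0\le j\le J-5$. Then $|\xi|\rho_w\rho_v^3\lesssim R^{-1+\varepsilon}$ and $|\xi|\rho_w\rho_v^2\gtrsim R^{J-j-1-\varepsilon}$. In particular,
$$[Z^{wv}-b_{w,v}]\le1,\qquad|\xi|\rho_w\rho_v^2\ge R^3.\tag{4.2}$$

A *decomposition of type $(n,n')$* is a family of numbers $\theta_{v,b}(w)\ge0$, indexed by $|w|=n$, $|v|=n'$ and $b\in\mathcal C_v$, with two properties:

1. The sum $\sum_b\theta_{v,b}(w)$ is $1$ or $0$. Accordingly we call $wv$ *retained* or *discarded*.
2. If $\theta_{v,b}(w)>0$, then $[Z^{wv}-b]\lesssim1$.

Its packets and its *cost* are
$$F_{v,b}=\sum_wp_w\,\theta_{v,b}(w)\,T_{Z^{wv}-b}\,\phi,\qquad S=\sum_vp_v\sum_b\|F_{v,b}\|^q .$$

**Claim.** *For $0\le j\le J-5$ there is a decomposition of type $(3j\ell,(J-j)\ell)$ whose retained words are typical, whose discarded words have total probability $O(R^{-\gamma})$, and whose cost satisfies*
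$$S\lesssim R^{-j(3\alpha-O(\varepsilon))(q-1)}\|\phi\|_q^q .$$

For $j=0$, retain the typical $v$ and put weight $1$ on a point of $\mathcal C_v$ within distance $1$ of $b_{\emptyset,v}$. The claim follows from (4.2) and Lemma 3.1. We pass from $j$ to $j+1$ in two steps.

**Lengthening $v$.** For $u\in\mathcal A^L$ put
$$\theta_{vu,c}(w)=\sum_b\psi_c(b^u)\,\theta_{v,b}(w).$$
Property 1 persists. The bound $C$ in property 2 becomes $\vartheta^LC+2$, so it stays bounded under repetition. The new packets are exactly those of Lemma 3.2. After $2\ell/L$ repetitions we have a decomposition of type $(3j\ell,(J-j+2)\ell)$, and the cost has grown by a factor of at most $R^{2\varepsilon(q-1)}$.

**Moving a block from $v$ to $w$.** Write the second word as $uv$, where $|u|=3\ell$ and $|v|=(J-j-1)\ell$. Discard everything belonging to $uv$ unless $uv$ is typical and $u$ is $v$-light. This deletes whole packets, so it does not increase the cost.

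For each remaining pair $(uv,b)$ with $\theta_{uv,b}\not\equiv0$, choose $w$ with $\theta_{uv,b}(w)>0$. Then choose $c\in\mathcal C_v$ with $[b_{wu,v}-c]\le1$, and write $(u,b)\to c$. By (4.2) and property 2, $[b-c]\lesssim1$. In particular, for given $u,v,c$ there are only $O(1)$ such points $b$. Define
$$\theta_{v,c}(w'u)=\sum_{b:\,(u,b)\to c}\theta_{uv,b}(w').$$
This is a decomposition of the required type. Its packets are
$$F_{v,c}=\sum_{(u,b)\to c}p_u\,T_{b-c}F_{uv,b}.$$

Let $\mathcal U$ be the set of words $u$ that occur in this sum. Take $u,u'\in\mathcal U$, with chosen words $w,w'$. Then $[b_{wu,v}-b_{w'u',v}]\le2$. By (H1) and $|\Delta_{w'u',v}|\lesssim1$, this implies
$$|\xi|\,|\beta_{wu,v}|\,|\Delta_{wu,v}-\Delta_{w'u',v}|\lesssim1 .$$
By (4.2) and (H3), for all $\omega,\omega'$ we get
$$|Y_v(\bar u\omega)-Y_v(\bar u'\omega')|\le C(R^{-3}+R^{-3+3\eta})\le r .$$
Since $u$ is $v$-light, it follows that $\sum_{u'\in\mathcal U}p_{u'}\le r^{\alpha-\varepsilon}$. Lemma 3.1 and Hölder's inequality now give
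$$\|F_{v,c}\|^q\lesssim r^{(\alpha-\varepsilon)(q-1)}\sum_{(u,b)\to c}p_u\|F_{uv,b}\|^q .$$
Multiplying by $p_v$ and summing over $v$ and $c$ proves the claim.

**Conclusion.** Take $j=J-5$. Retained words satisfy $[Z^{wv}]\lesssim|\xi|\rho_w\rho_v\lesssim R^{10}$. So each $v$ has $O(R^{40})$ non-zero packets. For every $\omega$,
$$\sum_{wv\text{ retained}}p_{wv}\,\phi(z-Z(wv\omega))=\sum_vp_v\sum_bF_{v,b}(z-b(\omega),\omega).$$
Take $L^q$ norms, average over $\omega$, and use Hölder's inequality:
$$\|\mathbb E\,\phi(\cdot-Z)\|_q\lesssim R^{-\gamma}\|\phi\|_q+R^{40/q'}S^{1/q}.$$
Since $J\ge1/\varepsilon$, this is (4.1). ∎

## 5. Proof of Theorem B and Corollary C

By Lemma 2.3, the hypotheses of Theorem B imply (ND). In this section we use only (ND) and total non-linearity.

**Lemma 5.1.** *Uniformly in $y\in K$ and $\beta_1,\beta_2\in\mathbb K$,*
$$\operatorname{osc}_\omega\operatorname{Re}\big(\beta_1N_\omega(y)+\beta_2N_\omega'(y)\big)\gtrsim|\beta_1|+|\beta_2| .$$

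*Proof.* Let $\mathcal V$ be the real span of the differences $N_\omega-N_{\omega'}$. It is non-zero by Lemma 2.4, and it is invariant under each $f_a^*$ by (2.2).

We first show that its $\mathbb K$-span is infinite-dimensional. Otherwise let $W\not\equiv0$ be the Wronskian of a basis with $n$ elements, and put $j=n(n+1)/2$. Invariance gives
$$(f_a')^j\,W\circ f_a=c_aW$$
for some constants $c_a$. A zero $y$ of $W$ would produce zeros at all the points $f_w(y)$, hence on all of $K$, contradicting (ND). So $W$ has no zeros, and $P=W'/(jW)$ satisfies $P=N[f_a]+f_a^*P$. Iterating gives $N_\omega=P$ for all $\omega$, a contradiction.

By compactness, it now suffices to show that $\phi\mapsto(\phi(y),\phi'(y))$ maps $\mathcal V$ onto $\mathbb K^2$ for every $y\in U$. Let $\mathcal Y$ be the set where this fails. It is the common zero set of a family of real-analytic determinants. The $1$-jet of $f_a^*\phi$ at $y$ is an invertible linear image of the $1$-jet of $\phi$ at $f_a(y)$, so $f_a(\mathcal Y)\subset\mathcal Y$. If $\mathcal Y\ne\emptyset$, then $K\subset\mathcal Y$, and (ND) gives $\mathcal Y=U$.

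For $d=1$ this says that any two elements of $\mathcal V$ have zero Wronskian, which is impossible.

For $d=2$ take $\phi=(\phi_1,\dots,\phi_4)\in\mathcal V^4$ with components independent over $\mathbb C$. The function
$$\det\big(\phi(y),\phi'(y),\overline{\phi(z)},\overline{\phi'(z)}\big)$$
is holomorphic in $y$, antiholomorphic in $z$, and zero for $y=z$. So it vanishes identically. Fix $z$ such that the last two vectors span a plane $H$. The image of $\phi$ in $\mathbb C^4/H\cong\mathbb C^2$ then has zero Wronskian, so its two coordinates are linearly dependent. This contradicts the independence of the $\phi_i$. ∎

### First application: the non-linearities

Fix $x\in K$. Put $y_v=f_{\bar v}(x_0)$ and
$$X(\omega)=N_\omega(x),\qquad\rho_w=r_{\bar w},\qquad s_v(\omega)=N_\omega(y_v),\qquad t_v(\omega)=N_\omega'(y_v).$$
Let $V=\operatorname{span}(1,s_\emptyset,t_\emptyset)$. By (2.2), modulo constants,
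$$s_v^a=f_a'(y_v)s_{va},\qquad t_v^a=f_a''(y_v)s_{va}+f_a'(y_v)^2t_{va}.$$
This change of basis and its inverse are uniformly bounded. So $V^v=\operatorname{span}(1,s_v,t_v)$, and Lemma 5.1 with (2.2) gives tameness and (H1).

Next, $X^{wv}(\omega)=\text{const}+\beta_{w,v}N_\omega(y_v+\Delta_{w,v})$, where
$$\beta_{w,v}=(f_{\bar v}\circ f_{\bar w})'(x),\qquad\Delta_{w,v}=f_{\bar v}(f_{\bar w}x)-y_v=O(\rho_v).$$
Taylor's formula and (2.2) give (H2). Finally,
$$|\Delta_{wu,v}-\Delta_{w'u',v}|\asymp\rho_v|f_{\bar u}f_{\bar w}x-f_{\bar u'}f_{\bar w'}x|,\qquad f_{\bar u}f_{\bar w}x=\pi(\bar u\omega)+O(\rho_u).$$
So (H3) holds with $Y_v=\pi$, by Lemma 2.2.

Thus the law $\sigma_x$ of $N_\omega(x)$ satisfies (1.3), uniformly in $x\in K$. Let $\varphi\ge0$ be a Schwartz function with compact spectrum that is at least $1$ on $B(0,2)$, and put $\varphi_r=r^{-d}\varphi(\cdot/r)$. Since $\|P_\lambda\varphi_r\|_q\lesssim\lambda^{d/q'}$, summing (1.3) over dyadic $\lambda\lesssim1/r$ gives
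$$S_q(\sigma_x,r)\lesssim r^{d(q-1)}\|\sigma_x*\varphi_r\|_q^q\lesssim r^{(\alpha-\varepsilon)(q-1)}.$$
So **the family $\{\sigma_x:x\in K\}$ has property (M).**

### Second application: the measure $\mu$

Put
$$X=\pi,\qquad\rho_w=r_w,\qquad V=\operatorname{span}(1,\pi,\pi^2),\qquad s_v=k_v\circ\pi,\qquad t_v=s_v^2 .$$
Let $k$ lie in the closure of $\{k_v\}$ and let $(\beta_1,\beta_2)\ne0$. The analytic function $\operatorname{Re}(\beta_1k+\beta_2k^2)\circ f_a$ is non-constant, so by (ND) it is non-constant on $K$. Compactness gives tameness and (H1).

Expanding $f_w$ to second order at $x_v$ gives (H2), with
$$\beta_{w,v}=r_vf_w'(x_v),\qquad\Delta_{w,v}=\tfrac12r_vN[f_w](x_v).$$
Both $N[f_{wu}](x_v)$ and $N_{\bar u\omega}(x_v)$ equal $N[f_u](x_v)+O(r_u)$. So (H3) holds with $Y_v(\omega)=N_\omega(x_v)$, by the first application. Proposition 4.1 now proves (1.3).

Suppose that $\alpha+\dim\nu>d$, and choose $s<\dim\nu$ with $\alpha+s>d$. Then $\nu$ is a countable sum of compactly supported measures $\nu_j$ satisfying $\nu_j(B(x,r))\lesssim_jr^s$. We have $\|P_\lambda\nu_j\|_1\lesssim1$ and $\|P_\lambda\nu_j\|_\infty\lesssim_j\lambda^{d-s}$. So (1.3) gives
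$$\|P_\lambda(\mu*\nu_j)\|_q\lesssim_j\lambda^{(d-s-\alpha+\varepsilon)/q'} .$$
This is summable for small $\varepsilon$, which proves (1.2). Lemma 2.1 gives (1.1), and Theorem B is proved. ∎

*Proof of Corollary C.* Take a maximal $Cr$-separated subset of $K$, with $C$ large. For each of its points take a word of $\mathcal W(r)$ whose cylinder contains it. A fraction $\gtrsim1/\log(1/r)$ of these words have a common length $n$. They form a strongly separated subsystem of $\Phi^n$. Along a suitable sequence $r\to0$, the dimension of its equal-weight measure tends to $\overline{\dim}_BK$. In particular $\dim_HK=\overline{\dim}_BK$, which gives the upper bound for $\dim_H(K+E)$.

By Lemma 2.2 we can make all the weights on $\Phi^n$ positive with an arbitrarily small loss of dimension. By Lemma 2.4, Theorem B applies to $\Phi^n$. Apply it with Frostman measures on $E$. ∎

## 6. Equidistribution of derivatives

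Assume the hypotheses of Theorem A. By §5, it remains to treat $d\ge3$, and $d=2$ when (ND) fails.

If (ND) holds, put $m=d$ and $k=\mathrm{id}$. Otherwise put $m=d-1$ and take $k$ from Lemma 2.3; it is bi-Lipschitz with bounded derivatives. **From now on $f_a$, $K$ and $\mu$ denote the objects conjugated by $k$.** Thus $K\subset\mathbb R^m$, and the measure in Theorem A is $h\mu$, where $h=k^{-1}$. Properties (D1)–(D4) and (M) persist, with the same numbers $r_w$. So does total non-linearity.

Each $f_a$ preserves $\mathbb R^m$ near $K$. For $d=2$ this is because $f_a$ is real on the perfect set $K$.

For $d\ge3$, let "sphere" include pairs of points and affine subspaces completed by $\infty$. Then $K$ lies in no proper subsphere of $\hat{\mathbb R}^m=\mathbb R^m\cup\{\infty\}$. For $m=d$ this follows from (ND). For $m=d-1$ it holds because otherwise $h(K)$ would lie in a sphere of codimension two, and hence in a hyperplane. Since $K\subset\hat{\mathbb R}^m\cap f_a^{-1}\hat{\mathbb R}^m$, each $f_a$ preserves $\hat{\mathbb R}^m$.

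We now take all derivatives within $\mathbb R^m$. So $Df_w(x)$ belongs to $G=\mathbb R_{>0}\cdot O(m)$, and $N_\omega(x)\in\mathbb R^m$.

**Lemma 6.1.** *Uniformly in unit vectors $e\in\mathbb R^m$, words $w$ and points $x\in K$,*
$$\operatorname{Var}_\omega\langle e,f_w(\pi\omega)\rangle\gtrsim r_w^2,\qquad\operatorname{Var}_\omega\langle e,N_\omega(x)\rangle\gtrsim1.$$

*Proof.* The maps in the closure of $\{k_w\}$ are injective if $m=1$ and Möbius if $m\ge2$. So none of them sends $K$ into a hyperplane of $\mathbb R^m$, and the first bound follows by compactness. For the second it suffices to show that, for each $x\in K$, the vectors $N_\omega(x)$ lie in no hyperplane.

Let $m=1$, and suppose $N_\omega(x)$ does not depend on $\omega$. By (2.2) the same holds at each point $f_w(x)$, hence on $K$, and hence everywhere by the identity theorem. This contradicts Lemma 2.4.

Let $m\ge2$. A Möbius map satisfies $N[f](x)=2\iota_x(f^{-1}\infty)$, where $\iota_x(z)=(z-x)/|z-x|^2$. So $N_\omega(x)=2\iota_x(z_\omega)$, where
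$$z_\omega=\lim_nf_{\omega_1}^{-1}\cdots f_{\omega_n}^{-1}(\infty).$$
The set $P=\{z_\omega\}$ is disjoint from $k(U)$ and satisfies $f_a^{-1}P\subset P$. If $P$ were a single point, sending it to $\infty$ would linearise $\Phi$. So there is a smallest sphere $\Sigma\supset P$, and minimality gives $f_a\Sigma=\Sigma$.

All orbits of $f_a$ but one converge to its attracting fixed point, which therefore lies in $\Sigma$. Hence $K\subset\Sigma$, and so $\Sigma=\hat{\mathbb R}^m$. Thus $\iota_x(P)$ lies in no hyperplane. ∎

Let $\varrho$ be an irreducible unitary representation of $G$. Let $(M_j)$ be an orthonormal basis of the Lie algebra $\mathbb RI\oplus\mathfrak{so}(m)$. The Casimir operator $-\sum d\varrho(M_j)^2$ is a scalar $T^2$, so
$$\sum_j|d\varrho(M_j)z|^2=T^2|z|^2\tag{6.1}$$
for every vector $z$. For functions $F$ on $K$ with values in the representation space, define
$$\mathcal L^nF(x)=\sum_{|u|=n}p_u\,\varrho(Df_u(x))^{-1}F(f_ux).$$
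Lipschitz norms below include the supremum norm.

**Lemma 6.2.** *There is $c>0$ such that $\|\mathcal L^nF\|_\infty\lesssim Te^{-cn}\|F\|_{\rm Lip}$, uniformly over all $\varrho$ with $T\ge1$.*

*Proof.* Unmarked norms in this proof are those of $L^2(\mu)$. Put
$$\Lambda_F(x)=\sup\Big\{\frac{|F(y)-F(x)|}{T|y-x|}:\ y\in K,\ 0<|y-x|\le1/T\Big\}.$$
Let $n$ be large and put $H=\mathcal L^nF$. The maps $x\mapsto\varrho(Df_u(x))^{-1}$ are $O(T)$-Lipschitz, so
$$\|\Lambda_H\|^2\le C_1\|F\|^2+C_1\vartheta^{2n}\|\Lambda_F\|^2.\tag{6.2}$$
Put $e_u(x)=\varrho(Df_u(x))H(x)-F(f_ux)$. The variance identity and the stationarity of $\mu$ give
$$\sum_up_u\|e_u\|^2=\|F\|^2-\|H\|^2 .$$

Let $\gamma>0$ be small. Choose $w\in\mathcal W(\gamma/T)$ with probability $p_w$, and then choose $x,y$ independently with law $f_w\mu$. Both points have law $\mu$, and $|x-y|\lesssim\gamma/T$.

Conformal maps satisfy $Df^{-1}\partial_zDf=\Gamma(N[f],z)$, where
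$$\Gamma(N,z)=\langle N,z\rangle I+zN^T-Nz^T .$$
Therefore
$$\varrho\big(Df_u(y)^{-1}Df_u(x)\big)=I+d\varrho\big(\Gamma(N[f_u](x),x-y)\big)+O(\gamma^2).$$
By the definition of $e_u$, the vector
$$H(y)-H(x)-d\varrho\big(\Gamma(N[f_u](x),x-y)\big)H(x)$$
thus has norm $\lesssim\gamma^2|H(x)|+|e_u(x)|+|e_u(y)|+\vartheta^n\Lambda_F(f_ux)$. Subtract these vectors for two independent random words $u,u'$, and put $\delta N=N[f_u](x)-N[f_{u'}](x)$. Squaring and averaging gives
$$\mathbb E\,|d\varrho(\Gamma(\delta N,x-y))H(x)|^2\lesssim\gamma^4\|H\|^2+\big(\|F\|^2-\|H\|^2\big)+\vartheta^{2n}\|\Lambda_F\|^2 .$$

Given $w$ and $x$, the vectors $\delta N$ and $x-y$ are independent. By Lemma 6.1, for large $n$ their second-moment matrices are at least $cI$ and $c(\gamma/T)^2I$ respectively. The values of the bilinear map $\Gamma$ span the Lie algebra. So by (6.1) the left side is $\gtrsim\gamma^2\|H\|^2$. Fixing $\gamma$ small, we obtain
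$$\|H\|^2\le(1-c_1)\|F\|^2+\vartheta^{2n}\|\Lambda_F\|^2,\tag{6.3}$$
where $c_1\in(0,1)$ does not depend on $n$ or $\varrho$.

By (6.2) and (6.3), for one large fixed $n$ the operator $\mathcal L^n$ multiplies the quantity $\|F\|^2+\frac{c_1}{2C_1}\|\Lambda_F\|^2$ by at most $1-c_1/2$. Also $\mathcal L$ does not increase the $L^2$ norm. Hence $\|\mathcal L^nF\|\lesssim e^{-cn}\|F\|_{\rm Lip}$ for all $n$. Finally, $\|\mathcal L^nF\|_{\rm Lip}\lesssim T\|F\|_{\rm Lip}$, so
$$|\mathcal L^{n+n'}F(x)|\le\sum_{|u|=n'}p_u|\mathcal L^nF(f_ux)|\le\|\mathcal L^nF\|+O(\vartheta^{n'}T\|F\|_{\rm Lip}).$$
Take $n'\in\{n,n+1\}$. ∎

Let $dg$ be Haar measure on $G$ and let $\Delta_G$ be its Laplacian.

**Corollary 6.3.** *There are $c>0$ and $j_0\in\mathbb N$ with the following property. Let $\Psi\ge0$ be a compactly supported function on $K\times G$, smooth in $g$, and put $\|\Psi\|_\sharp=\max_{0\le j\le j_0}\int\|\Delta_G^j\Psi(\cdot,g)\|_{\rm Lip}\,dg$. Then for all $x\in K$ and all $n$,*
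$$\sum_{|v|=n}p_v\Psi(f_vx,Df_v(x))\lesssim\iint\Psi\,d\mu\,dg+e^{-cn}\|\Psi\|_\sharp .$$

*Proof.* Put $\hat\Psi(y,\varrho)=\int\Psi(y,g)\varrho(g)\,dg$. By Fourier inversion on $G\cong\mathbb R\times O(m)$, the left side is the integral of $\operatorname{tr}\mathcal L^n\hat\Psi(\cdot,\varrho)(x)$ against Plancherel measure.

The representations with $T<1$ have bounded dimension and finite Plancherel mass. Each contributes at most a constant times
$$\sum_vp_v\int\Psi(f_vx,g)\,dg\le\iint\Psi\,d\mu\,dg+O(\vartheta^n\|\Psi\|_\sharp).$$
For $T\ge1$, use Lemma 6.2 and the bound $\|\hat\Psi(\cdot,\varrho)\|_{\rm Lip}\le T^{-2j_0}\|\Psi\|_\sharp$. Dimensions and Plancherel mass grow polynomially in $T$, so the integral converges for large $j_0$. ∎

## 7. Proof of Theorem A

By Lemma 2.1, it suffices to show that $h\mu*\nu$ is absolutely continuous when $\nu$ has exact dimension $s>d-\alpha$. We regard $h$ as a map from a neighbourhood of $K$ in $\mathbb R^m$ to $\mathbb R^d$.

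### Localisation

We may assume that, uniformly in unit vectors $e\in\mathbb R^d$ and $t>0$,
$$\operatorname{diam}\{y\in K:|Dh(y)^Te|\le t\}\lesssim t.\tag{7.1}$$
For $m=d$ this is trivial. For $m=d-1$, the quantity $|Dh(y)^Te|$ is comparable to the angle between $e$ and the normal line of the image hypersurface at $h(y)$. So (7.1) holds on a small neighbourhood of any point where the Gauss map is a local diffeomorphism.

If $d\ge3$, the hypersurface is a round sphere, so every point qualifies. If $d=2$, its curvature is analytic. It does not vanish identically near any point of $K$, because no cylinder of the original system lies in a line. So all but finitely many points of $K$ qualify.

By (D4), $h\mu$ is therefore a countable sum of measures $p_w(h\circ f_w)\mu$ for which $h\circ f_w$ satisfies (7.1). We treat each separately, and rename $h\circ f_w$ as $h$.

### An averaged Fourier bound

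Fix a small $\varepsilon>0$ and a large integer $J$. Constants in $O(\varepsilon)$ depend only on $d$. For large $\lambda$ choose $\ell\in\mathbb N$ such that $R=e^{\chi\ell}$ satisfies $\lambda\asymp R^{J+d+3}$. Let
$$K'=\{x\in K:\mu(B(x,r))\le R^\varepsilon r^\alpha\text{ for all }r\ge1/R\}.$$
Property (M) and Markov's inequality at dyadic scales give $\mu(K\setminus K')\lesssim R^{-\gamma}$ for some $\gamma>0$.

Call $u\in\mathcal A^{(d+2)\ell}$ *good* if $R^{-\varepsilon}\le R^{d+2}r_u\le R^\varepsilon$. Call $v\in\mathcal A^{J\ell}$ *good* if $R^{-\varepsilon}\le R^Jr_v\le R^\varepsilon$ and $f_v(K)$ meets $K'$. Put $\mu_{v,u}=(h\circ f_{vu})(\mu|_{K'})$. By (D3), after decreasing $\gamma$, we have in total variation
$$\Big\|h\mu-\sum_{v,u\text{ good}}p_vp_u\,\mu_{v,u}\Big\|\lesssim R^{-\gamma}.\tag{7.2}$$

We claim that for good $u$ and $|\xi|\asymp\lambda$,
$$\sum_{v\text{ good}}p_v|\hat\mu_{v,u}(\xi)|^2\lesssim R^{-\alpha+O(\varepsilon)}.\tag{7.3}$$

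Put $\sigma=k_u(\mu|_{K'})$. Linearising $h\circ f_v$ at $x_u$ changes the phase by $O(\lambda r_vr_u^2)=O(R^{-d})$. Thus
$$|\hat\mu_{v,u}(\xi)|\le|\hat\sigma(r_ug^TDh(y)^T\xi)|+O(R^{-d}),\qquad(y,g)=(f_vx_u,Df_v(x_u)).$$

Choose cutoffs $\eta_1,\eta_2$ with values in $[0,1]$ as follows. The function $\eta_1(y)$ is $R$-Lipschitz, equals $1$ within distance $1/R$ of $K'$, and vanishes beyond distance $2/R$. The function $\eta_2(g)$ is a smooth function of $\log\|g\|$ with bounded derivatives. It equals $1$ at every $Df_v(x_u)$ with $v$ good, and it is supported where $R^{-2\varepsilon}\le R^J\|g\|\le R^{2\varepsilon}$. Apply Corollary 6.3 with $n=J\ell$ to
$$\Psi(y,g)=\eta_1(y)\,\eta_2(g)\,|\hat\sigma(r_ug^TDh(y)^T\xi)|^2 .$$
On the support of $\Psi$, the argument of $\hat\sigma$ has size $O(R^2)$ and Lipschitz constant $O(R^2)$ in $y$. So $\|\Psi\|_\sharp\lesssim R^{4j_0+3}$. We fix $J$ so large that the error term $e^{-cJ\ell}\|\Psi\|_\sharp$ is $O(R^{-d})$.

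For the main term, the average of $|\hat\sigma|^2$ over $B(0,t)\subset\mathbb R^m$ is
$$\lesssim\sup_z\sigma(B(z,1/t))\lesssim R^\varepsilon\min\{1,\,t^{-\alpha}+R^{-\alpha}\}.$$
For $\zeta\ne0$, the map $g\mapsto g^T\zeta$ sends Haar measure on a dyadic shell of $G$ to a measure comparable with normalised Lebesgue measure on an annulus. Summing over $O(\log R)$ shells, and writing $e=\xi/|\xi|$, we get
$$\int\Psi(y,g)\,dg\lesssim R^{O(\varepsilon)}\eta_1(y)\min\{1,(R|Dh(y)^Te|)^{-\alpha}\}.$$
By (7.1), for $t\ge1/R$ the set $\{y\in K:\eta_1(y)>0,\ |Dh(y)^Te|\le t\}$ lies in a ball of radius $O(t)$ centred in $K'$. So its $\mu$-measure is $O(R^\varepsilon t^\alpha)$. Summing over dyadic $t$ proves (7.3).

### Conclusion

Put $\delta=\varepsilon/(J+d+3)$. By exact-dimensionality and Egorov's theorem, $\nu$ is a countable sum of compactly supported measures, each with the following two properties for $0<r<1$. Balls of radius $r$ have mass $O(r^{s-\delta})$, and the support meets $O(r^{-s-\delta})$ grid cubes of side $r$. We may assume that $\nu$ is one of these measures.

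Let $\rho=R^{1+3\varepsilon}/\lambda$, and let $\nu_Q$ be the restriction of $\nu$ to a grid cube $Q$ of side $\rho$. For good $v$ and $u$, the measure $\mu_{v,u}*\nu_Q$ is supported in a ball of radius $O(\rho)$. Cauchy–Schwarz and the decay of the kernel of $P_\lambda$ give
$$\|P_\lambda(\mu_{v,u}*\nu_Q)\|_1\lesssim\rho^{d/2}\|\mu_{v,u}*P_\lambda\nu_Q\|_2+R^{-1}\nu(Q).$$
By Plancherel's theorem and (7.3),
$$\sum_{v\text{ good}}p_v\|\mu_{v,u}*P_\lambda\nu_Q\|_2\lesssim R^{-\alpha/2+O(\varepsilon)}\|P_\lambda\nu_Q\|_2 .$$
The two properties of $\nu$ give
$$\|P_\lambda\nu_Q\|_2^2\lesssim\nu(Q)\lambda^{d-s+\delta},\qquad\sum_Q\nu(Q)^{1/2}\lesssim\rho^{-(s+\delta)/2}.$$
Combining these estimates with (7.2), we obtain
$$\|P_\lambda(h\mu*\nu)\|_1\lesssim R^{-\gamma}+R^{-1}+R^{-\alpha/2+O(\varepsilon)}(\rho\lambda)^{(d-s)/2}\lambda^\delta .$$
The last term is $\lesssim R^{(d-s-\alpha)/2+O(\varepsilon)}$. For small $\varepsilon$ the whole bound is at most a negative power of $\lambda$, so it is summable over dyadic $\lambda$. Hence $h\mu*\nu$ is absolutely continuous. ∎
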